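\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}^2}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Eex}{\mathcal{E}_{\eta,\xi}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hd}{\mathcal{H}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\mm}{\mathbf{m}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\dx}[1]{\,\mathrm{d}#1}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\id}{\mathrm{Id}}
\newcommand{\Sym}{\mathrm{Sym}_0}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Crystallization of nematic colloids in an external field}
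\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $N$ spherical particles with homeotropic anchoring in a nematic liquid crystal, described by the Landau-de Gennes energy with a strong external field. Both the positions of the particles and the order parameter are unknowns, and no symmetry is assumed. In a range of parameters which contains the whole dipole regime of a single particle and part of its Saturn ring regime, we prove that ground states crystallize: all but a vanishing fraction of the particles lie in large hexagonally packed monolayers perpendicular to the field. We compute the limiting energy per particle, and we show that the local crystalline order persists at any fixed temperature and arbitrarily low density. The estimates are uniform in $N$. The main step is a sharp inequality in the Voronoi cells of three dimensional sphere packings, which extends Thue's theorem from planes to surfaces and is proved by an explicit calibration.
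\end{abstract}

\section*{Introduction}

A particle immersed in a nematic liquid crystal distorts the alignment of the surrounding molecules. If the molecules stand perpendicular to its surface, a defect has to accompany it. This is either a point, and one speaks of a dipole, or a loop around the equator, called a Saturn ring \cite{Stark}. Much of the interest in these structures comes from what happens when many particles are present. The distortions produce forces far stronger than thermal noise, and the particles assemble into chains \cite{PSLW}, two dimensional crystals \cite{Musevic} and entangled clusters \cite{Ravnik}.

For one particle there is a detailed mathematical theory. Small and large spheres without a field are studied in \cite{ABL1,ABGL}, and very strong fields in \cite{ABL2}. Alouges, Chambolle and Stantejsky \cite{ACS1} identified the scaling in which the dipole and the ring compete, and derived an effective energy for rotationally equivariant maps. In \cite{ACS2} they removed the symmetry assumption and treated particles of general shape; see \cite{Stantejsky} for numerical minimizers of the resulting energy. Rigorous results on several particles concern prescribed, well separated positions. They give far field expansions and interaction energies \cite{ABLV,BLSV} or homogenized models \cite{BCG,CZ}. To our knowledge, it has not been shown that minimizing the energy of a nematic produces an ordered arrangement of the particles.

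We prove such a result for the model of \cite{ACS1}. Given a set $X$ of $N$ centres, the liquid crystal fills the complement $\Omega_X$ of the corresponding unit balls and has the energy
$$ \Eex(Q)=\int_{\Omega_X}\frac12|\nabla Q|^2+\frac1{\xi^2}f(Q)+\frac1{\eta^2}g(Q)\dx x\,. $$
The bulk potential $f$ favours uniaxial tensors and $g$ favours the field direction $\ee_3$. As $\eta\to0$ with $\eta|\ln\xi|\to\beta$, the rescaled energy $\eta\Eex$ takes the following values, where $c_*$ and $\beta_c$ are explicit constants.
\begin{enumerate}
\item An isolated dipole costs $4\pi c_*$ \cite{ACS1}.
\item An isolated Saturn ring costs $2\pi c_*(1+\beta/\beta_c)$ \cite{ACS1}. The two exchange optimality at $\beta=\beta_c$.
\item If $\beta\in[\beta_c/3,\infty]$ and $N\to\infty$, the minimum over $X$ and $Q$ is $4\sqrt3\,c_*$ per particle. This is proved here.
\end{enumerate}
The third value is smaller than the other two, and it has a simple meaning. An inversion wall, across which the director turns from $\ee_3$ to $-\ee_3$, costs $2c_*$ per unit area. A sphere whose equator lies in a horizontal wall costs exactly as much as the piece of wall it replaces. The particles therefore share as little wall as possible, and $2\sqrt3$ is the area per disc in the hexagonal packing. Our main theorem says that nothing else is as good. In every state of nearly minimal energy, almost every particle is the centre of a large, nearly perfect, horizontal patch of the triangular lattice.

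Crystallization theorems are known for certain pair potentials in the plane \cite{HR,Theil} and for certain two and three body potentials in space \cite{FT}; see the review \cite{BL}. Here the interaction is a many body one, defined through a nonconvex field theory, and the particles in space select a two dimensional lattice. A competing wall can bend, branch into several sheets, slide along the spheres or end on disclination lines, and a particle can touch twelve others instead of six. We handle all of this inside the Voronoi cell of one particle, truncated at radius $2/\sqrt3$. That truncation comes from the proof of Thue's theorem based on Rogers' ideas \cite{Rogers,Hales}. The new ingredient is a divergence free vector field, built from the neighbours of the particle, which calibrates the hexagonal cell and gives the same lower bound in every other cell.

Three questions remain open. We do not identify the ground states for $\beta<\beta_c/3$, and we do not determine how different monolayers are stacked. Nor do we address the symmetry of the minimizer around a single particle, conjectured in \cite{ACS1}.

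The paper is organized as follows. Section 1 introduces the model and the cells, and Section 2 states the results. In Section 3 we bound the energy of a cell from below by a functional on $BV$. Section 4 constructs a competitor. In Section 5 we solve the limit problem and deduce the theorems.

\section{Definitions and preliminaries}

\begin{definition}
Let $\Sym$ be the space of symmetric traceless $3\times3$ matrices. For $a,b,c>0$ set
$$ f(Q)=C-\frac a2\tr(Q^2)-\frac b3\tr(Q^3)+\frac c4\big(\tr(Q^2)\big)^2\,,\qquad g(Q)=\sqrt{\frac23}-\frac{Q_{33}}{|Q|}\,, $$
with $g(0)=0$ and with $C$ chosen so that $\min f=0$.
\end{definition}

The zero set of $f$ is $\N=\{s_*(\nn\otimes\nn-\frac13\id):\nn\in\Sph\}$, where $s_*=(b+\sqrt{b^2+24ac})/(4c)$. We write $d(Q)=\dist(Q,\N)$ and $Q_\infty=s_*(\ee_3\otimes\ee_3-\frac13\id)$. If $d(Q)$ is small, the nearest point of $\N$ determines a unit vector $\nn$ up to sign, which we call the director of $Q$. We use the following facts from \cite[Section 1]{ACS1}.

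\begin{proposition}\label{prop:fg}
One has $g\ge0$ and $f\geq c_0\min\{d^2,1\}$ for some $c_0>0$. Where $d(Q)$ is small enough,
$$ \tfrac12|\nabla Q|^2\ge(1-Cd(Q))\,s_*^2|\nabla\nn|^2\,,\qquad g(Q)\ge\sqrt{3/2}\,(1-\nn_3^2)-Cd(Q)\,. $$
Both inequalities are equalities for maps with values in $\N$.
\end{proposition}

\begin{definition}
A \emph{packing} is a finite set $X\subset\RR^3$ whose points are at mutual distance at least $2$. It is a \emph{configuration} if all distances are larger than $2$. For a configuration, let $\Omega_X=\RR^3\setminus\bigcup_{x\in X}\overline{B_1(x)}$. Let $\A(X)$ be the set of $Q\in Q_\infty+H^1(\Omega_X,\Sym)$ which equal $s_*(\nu\otimes\nu-\frac13\id)$ on $\partial\Omega_X$, where $\nu$ is the outer normal of the balls. We put
$$ \Eex(X)=\inf_{Q\in\A(X)}\Eex(Q)\,,\qquad e_N(\eta,\xi)=\inf_{\#X=N}\eta\,\Eex(X)\,. $$
\end{definition}

We write $\Eex(Q,U)$ for the energy in a subset $U$. Throughout, $r_*=2/\sqrt3$.

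\begin{definition}
The \emph{cell} of a point $x$ of a packing $X$ is
$$ K(X,x)=\{p\in\RR^3: 1<|p-x|<r_*\,,\ |p-x|<|p-y|\ \text{ for all } y\in X\setminus\{x\}\}\,. $$
\end{definition}

The cells of a configuration are disjoint subsets of $\Omega_X$. Take $x=0$. Only the \emph{neighbours} $y_j=2d_j\omega_j$, with $\omega_j\in\Sph$ and $1\le d_j<r_*$, affect the cell $K$, and their number is bounded by an absolute constant. To each neighbour we associate the cap $C_j=\{\omega\in\Sph:\omega\cdot\omega_j>d_j/r_*\}$. Its angular radius $\alpha_j$ is at most $\pi/6$, with equality exactly if $d_j=1$.

\begin{lemma}\label{lem:caps}
The caps $C_j$ are pairwise disjoint.
\end{lemma}

\begin{proof}
If $\omega\in C_j\cap C_k$, then $p=r_*\omega$ is at distance less than $r_*$ from $y_j$ and from $y_k$. This gives the contradiction
$$ 12\le|y_j|^2+|y_k|^2+|y_j-y_k|^2\le3\big(|p|^2+|p-y_j|^2+|p-y_k|^2\big)<9r_*^2=12\,.\qedhere $$
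\end{proof}

Let $(\vartheta,\phi)$ be polar coordinates on $C_j$ about $\omega_j$. Then
\begin{equation}\label{eq:cell}
K=\{r\omega:1<r<\rho(\omega)\}\,,\qquad \rho=\frac{d_j}{\cos\vartheta}\ \text{ on }C_j\,,\qquad \rho=r_*\ \text{ elsewhere.}
\end{equation}
The cell is pinched at the \emph{contact points}, that is, at the $\omega_j$ with $d_j=1$. Away from them a function $v\in BV(K)$ has a trace on $\Sph$. The limit energy of the cell is
\begin{equation}\label{eq:J}
J_K(v)=|Dv|(K)+\int_{\Sph}(1-v\,\omega_3)\dx\omega\,,\qquad v\in BV(K,[-1,1])\,.
\end{equation}
Here $v$ stands for the vertical component of the director, oriented along $\nu$ on the particle. The first term measures walls, and the second one the layer in which the director turns from $\nu$ to $\pm\ee_3$.

\section{Scaling and statement of results}

The parameters $\xi$ and $\eta$ are the nematic and the magnetic coherence length in units of the particle radius. Set
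$$ c_*=\sqrt[4]{24}\,s_*\,,\qquad \beta_c=\frac{2\sqrt[4]{24}}{\pi s_*}\,. $$
We let $\eta\to0$ and assume that $\xi=\xi(\eta)\in(0,1)$ satisfies
\begin{equation}\label{eq:H}
\liminf_{\eta\to0}\eta|\ln\xi|\ge\frac{\beta_c}3\,,\qquad\text{that is,}\qquad \liminf_{\eta\to0}\frac\pi2s_*^2\,\eta|\ln\xi|\ge\frac{c_*}3\,.
\end{equation}
The lower limit may be infinite. In particular, $\xi$ is smaller than any power of $\eta$.

\begin{definition}
Let $\Lambda\subset\RR^2\times\{0\}$ be the triangular lattice generated by $a_1=(2,0,0)$ and $a_2=(1,\sqrt3,0)$. Let $R\ge2$ and $0<\delta<\frac12$.
\begin{enumerate}
\item A particle $x\in X$ is \emph{$(R,\delta)$-crystalline} if, for some rotation $O$ about $\ee_3$, every point of $x+O(\Lambda\cap\overline{B_R})$ is at distance less than $\delta$ from $X$. The number of particles which are not is denoted by $N_{R,\delta}(X)$.
\item A $(2,\delta)$-crystalline particle is called \emph{$\delta$-regular}.
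\item Two distinct particles are \emph{adjacent} if $|x-y|\le2+2\delta$ and $|x_3-y_3|\le2\delta$. A \emph{$\delta$-raft} is a connected component of the set of $\delta$-regular particles for this relation.
\end{enumerate}
\end{definition}

A configuration of $N$ particles is an \emph{almost ground state} if $\eta\,\Eex(X)\le e_N(\eta,\xi)+\sqrt N$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:H}. There are constants $C,\delta_0>0$ and a function $\epsilon(\eta)$, tending to zero with $\eta$, such that the following holds for all $N\ge1$.
\begin{enumerate}
\item Ground state energy: for small $\eta$,
\begin{equation}\label{eq:energy}
-\epsilon(\eta)N\le e_N(\eta,\xi)-4\sqrt3\,c_*N\le C\sqrt N+\epsilon(\eta)N\,.
\end{equation}
\item Crystallization: for all $R,\delta$ there are $\gamma,\eta_0>0$, independent of $N$, such that for $\eta\le\eta_0$ every configuration of $N$ particles satisfies
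\begin{equation}\label{eq:coercive}
\eta\,\Eex(X)\ge\big(4\sqrt3\,c_*-\epsilon(\eta)\big)N+\gamma\,N_{R,\delta}(X)\,.
\end{equation}
In particular, almost ground states satisfy $N_{R,\delta}(X)\le C_{R,\delta}\big(\sqrt N+\epsilon(\eta)N\big)$.
\item Size of the crystals: let $\delta\le\delta_0$, $\eta\le\eta_0(\delta)$ and $M\ge1$. In an almost ground state, the fraction of particles which do not lie in a $\delta$-raft of more than $M$ particles is at most $C_\delta\sqrt M\,\big(N^{-1/2}+\epsilon(\eta)\big)$.
\end{enumerate}
\end{theorem}

The order survives thermal motion of the particles. Confine the centres to a cube of volume $N/\varrho$, the liquid crystal still filling all of $\Omega_X$. Let $\mathbb P$ be the probability measure on such configurations with density proportional to $\exp(-\Eex(X)/T)$.

\begin{theorem}\label{thm:gibbs}
Assume \eqref{eq:H}. Fix $T>0$, $0<\varrho\le\frac1{30}$, $t>0$ and $R,\delta$ as above. There are $c_1,\eta_0,N_0>0$ such that
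$$ \mathbb P\big(N_{R,\delta}\ge tN\big)\le e^{-c_1N/\eta}\qquad\text{for all }\eta\le\eta_0\,,\ N\ge N_0\,. $$
\end{theorem}

\begin{remark}
\begin{enumerate}
\item The limits $\eta\to0$ and $N\to\infty$ may be taken in any order or together. If $\eta\to0$ first, only $O(\sqrt N)$ particles are not crystalline, and most particles lie in rafts containing a positive fraction of all particles.
\item Some lower bound on $\beta$ is necessary for \eqref{eq:energy}. A single Saturn ring costs less than $4\sqrt3\,c_*$ when $\beta/\beta_c<2\sqrt3/\pi-1\approx0.103$.
\item The competitors giving the upper bound take values in $\N$ and have no line defect. That bound holds for every $\xi$.
\end{enumerate}
\end{remark}

\section{Lower bound}

The next proposition is related to the lower bounds of \cite{ACS1,ACS2}. We give a direct proof because the cells vary and can degenerate, and because $\beta=\infty$ is allowed. The idea is to orient the director along rays issued from the centre of the particle. The result jumps across the radial shadows of the disclination lines. Since the cell is thin, \eqref{eq:H} ensures that a line costs at least as much as a wall covering its shadow.

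\begin{proposition}\label{prop:lower}
Assume \eqref{eq:H} and let $\eta_k\to0$. Let $X_k$ be configurations containing $0$, with cells $K_k=K(X_k,0)$. Suppose that the neighbours of $0$ converge, and let $K$ be the cell of the limit packing. If $Q_k\in\A(X_k)$ and $\eta_k\E_{\eta_k,\xi_k}(Q_k,K_k)\to E_*<\infty$, then there is $v\in BV(K,[-1,1])$ with $c_*J_K(v)\le E_*$.
\end{proposition}

We omit the index $k$ from $\eta$, $\xi$ and $Q$. The radial functions \eqref{eq:cell} of $K_k$ converge uniformly to that of $K$.

\subsection{Preliminaries}

Only the values of $g$ near $\N$ will be used. We may therefore replace $g$ by a bounded continuous minorant which agrees with it near $\N$, and then assume by density that $Q$ is smooth up to $\Sph$. We extend $Q$ to $\frac12<|x|\le1$ by the uniaxial tensor with director $x/|x|$.

On $G=\{x\in K_k:d(Q(x))<\eta\}$ define
$$ e^{\rm w}=c_*|\nabla\nn|\sqrt{1-\nn_3^2}\,,\qquad e^{\rm l}=\Big(\sqrt\eta\,s_*|\nabla\nn|-\sqrt[4]{3/2}\,\sqrt{(1-\nn_3^2)/\eta}\Big)^2\,, $$
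and set both to zero elsewhere. They will account for walls and for lines, respectively. On $G$ we have
\begin{equation}\label{eq:densities}
e^{\rm w}\ge c_*|\nabla\nn_3|\,,\qquad e^{\rm l}\ge(1-\eta)\,\eta s_*^2|\nabla\nn|^2-C\eta^{-2}\,,
\end{equation}
and $e^{\rm w}+e^{\rm l}=\eta s_*^2|\nabla\nn|^2+\sqrt{3/2}\,(1-\nn_3^2)/\eta$. Since $c_0d^2\xi^{-2}-Cd\eta^{-2}\ge-C\xi^2\eta^{-4}$, Proposition \ref{prop:fg} gives
$$ \int e^{\rm w}+e^{\rm l}\dx x\le E_*+o(1)\,. $$
Along a subsequence, $e^{\rm w}$ and $e^{\rm l}$ converge weakly to measures $\mu^{\rm w}$ and $\mu^{\rm l}$ on $\overline K$ with
\begin{equation}\label{eq:mass}
\mu^{\rm w}(\overline K)+\mu^{\rm l}(\overline K)\le E_*\,.
\end{equation}

Let $x=r\omega\in K_k$. If $d(Q)<\eta$ on the segment $[\omega,x]$, we choose the director continuously along it, starting from $\nn(\omega)=\omega$, and put $v_k(x)=\nn_3(x)$. Otherwise we put $v_k(x)=0$. A ray on which $d(Q)$ reaches the value $\eta$ carries a one dimensional energy of at least $\eta^2/(C\xi)$. Such rays therefore fill a solid angle $O(\xi\eta^{-3})$. As $\int_G(1-\nn_3^2)\le C\eta$, it follows that
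\begin{equation}\label{eq:vk}
\int_{K_k}(1-v_k^2)\dx x\to0\,.
\end{equation}
Let $v:K\to[-1,1]$ be a weak$^*$ limit of the functions $v_k$, extended by zero.

\subsection{Lower bound near singularities}

We use the ball construction of Jerrard and Sandier \cite{Jerrard,Sandier}; see \cite{Canevari} for the Landau-de Gennes setting. Its geometric part is the following statement \cite[Theorem 4.2]{SS}. A finite family of disjoint closed discs of total radius $r_0$ can be grown into families of disjoint closed discs, with increasing union and total radius $e^tr_0$ at time $t\ge0$. Except at finitely many merging times, each disc is dilated about its centre at the rate $e^t$.

We call a disc \emph{non-orientable} if the director is defined on its boundary and admits no continuous choice of sign there.

\begin{lemma}\label{lem:discs}
Let $D\subset\RR^2$ be bounded and let $D_h$ be its $h$-neighbourhood. Let $Q$ be Lipschitz on $D_h$, smooth where $Q\notin\N$, with $\int_{D_h}|\nabla Q|^2+\xi^{-2}f(Q)\le\eta^{-2}$. If $\eta$ is small, depending on $h$, then $D\cap\{d(Q)\ge\eta\}$ is covered by finitely many disjoint closed discs in $D_{h/2}$ of total radius at most $\eta^4$. One has $d(Q)<\eta$ on their boundaries, and every non-orientable disc $B$ of the family satisfies
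$$ \int_{B\cap\{d(Q)<\eta\}}|\nabla\nn|^2\ge\frac\pi2\big(|\ln\xi|-C|\ln\eta|\big)\,. $$
\end{lemma}

\begin{proof}
Take a smooth function of $d(Q)$ which is $0$ for $d\le\eta/2$ and $1$ for $d\ge\eta$. Multiply it by a cutoff which is supported in $D_h$ and equals $1$ on $D_{h/2}$, and call the product $u$. Since $f\ge c_0\eta^2/4$ where $u\ne0$, the energy bound gives $\int|\nabla u|\le C\xi\eta^{-4}$. Hence some regular level set of $u$ has length at most $C\xi\eta^{-4}$. Enclosing each of its components in a disc and merging, we cover $\{u=1\}$ by the interiors of disjoint discs of total radius at most $C\xi\eta^{-4}$.

We grow these discs until the total radius is $\eta^4$, which takes a time of at least $|\ln\xi|-C|\ln\eta|$, and we keep those which meet $D\cap\{d(Q)\ge\eta\}$. A non-orientable final disc contains a non-orientable disc at every earlier time. On the boundary of such a disc, of radius $r$, the director turns by at least $\pi$, so that $\oint|\nabla\nn|^2\ge\pi/(2r)$. We conclude by integrating over the disjoint annuli swept out during the growth.
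\end{proof}

\subsection{Lower bound away from singularities}

For $\zeta\in C_c(K)$, extended by zero, define
$$ S\zeta(x)=\frac1{|x|}\int_{|x|}^\infty\zeta\Big(r\frac x{|x|}\Big)\,r\dx r\,. $$
Since $(r_*^2-1)/2=1/6$, we have
\begin{equation}\label{eq:shadow}
|S\zeta|\le\tfrac16\sup|\zeta|\quad\text{on }\overline K\,.
\end{equation}

\begin{lemma}\label{lem:slices}
For every unit vector $\uu$ and every $\zeta\in C^1_c(K)$,
$$ c_*\Big|\int_Kv\,\partial_\uu\zeta\dx x\Big|\le\int|\zeta|\dx\mu^{\rm w}+6\int S|\zeta|\dx\mu^{\rm l}\,. $$
\end{lemma}

\begin{proof}
Let $\rho_\uu$ be the distance to the axis $\RR\uu$. We may assume that $\zeta$ vanishes near this axis, because $v$ is bounded and a line can be cut out by functions whose gradients are arbitrarily small in $L^1$. Choose an open set $V\subset\Sph$, whose closure avoids $\pm\uu$ and the contact points, and a small $h'>0$ such that
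$$ \mathrm{supp}\,\zeta\subset U=\{r\omega:\omega\in V,\ \tfrac34<r<\rho(\omega)-h'\}\,. $$
For large $k$, a fixed neighbourhood of $U$ lies in $K_k\cup\{\frac12<|x|\le1\}$.

We slice by the half planes $H$ bounded by $\RR\uu$. Outside a set of angles of measure $O(\eta)$, Lemma \ref{lem:discs} applies to $D=H\cap U$. The exceptional half planes contribute $O(\eta)$ to $\int v_k\partial_\uu\zeta$. Fix one of the others. By \eqref{eq:densities} and \eqref{eq:H}, each non-orientable disc satisfies
\begin{equation}\label{eq:vortex}
\int_Be^{\rm l}\dx\Hd^2\ge\frac{c_*}3-o(1)\,,
\end{equation}
uniformly in $H$. The part of $B$ inside the particle is negligible here, because $\nabla\nn$ is bounded in it.

Extend the line field $\pm\nn$ from the boundary of each disc to its interior, constantly along the radii of the disc. Orient the resulting field along the rays issued from the origin, starting with $\nn=x/|x|$ at $|x|=\frac34$. Let $\tilde v$ be its third component outside the discs, and let $\tilde v=0$ inside. Then $\tilde v=v_k$ on every ray which misses the discs, so $\|\tilde v-v_k\|_{L^1(D\cap K)}=O(\eta^4)$. The orientation is continuous except across the half lines $\{tp:t\ge1\}$, where $p$ is the centre of a non-orientable disc. There $\tilde v$ jumps by at most $2$. It also jumps on the boundaries of the discs, whose total length is $O(\eta^4)$. Since $\partial_\uu\rho_\uu=0$ and $\rho_\uu(tp)=t\rho_\uu(p)$, integration by parts in $H$ gives
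$$ c_*\Big|\int_H\rho_\uu v_k\,\partial_\uu\zeta\Big|\le\int_H\rho_\uu|\zeta|\,e^{\rm w}+2c_*\sum_p\rho_\uu(p)\,S|\zeta|(p)+O(\eta^4)\,. $$
By \eqref{eq:vortex} and the uniform continuity of $\rho_\uu S|\zeta|$, the term containing the sum is at most
$$ 6\int_H\rho_\uu\,S|\zeta|\,e^{\rm l}+o(1)\int_{H}\rho_\uu\,e^{\rm l}\,. $$
We integrate over the angle of $H$ and let $k\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:lower}]
Let $F\in C^1_c(K,\RR^3)$ with $|F|\le1$, and let $t>0$. Take a fine partition of unity $\chi_i$ and points $x_i\in\mathrm{supp}\,\chi_i$. Write $F=\sum\chi_iF(x_i)+F'$ and expand the small remainder $F'$ in the coordinate vectors. This represents $F$ as a finite sum $\sum\zeta_l\uu_l$ with constant unit vectors $\uu_l$ and $\sum|\zeta_l|\le1+t$. Lemma \ref{lem:slices} and \eqref{eq:shadow} then show that $v\in BV(K)$ and
\begin{equation}\label{eq:BV}
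c_*|Dv|(K)\le\mu^{\rm w}(K)+\mu^{\rm l}(\overline K)\,.
\end{equation}

For the boundary term, let $V\subset\Sph$ be compact and disjoint from the contact points, and let $t$ be small. On a ray with $\omega\in V$ along which $d(Q)<\eta$, we have for $1<r<1+t$
$$ \frac1{c_*}\int_1^{1+t}e^{\rm w}(r'\omega)\dx r'\ge|v_k(r\omega)-\omega_3|\ge v_k(r\omega)^2-v_k(r\omega)\,\omega_3\,. $$
We average over $r$, integrate over $V$ and use \eqref{eq:vk}. In the limit,
$$ c_*\int_V\frac1t\int_1^{1+t}\big(1-v(r\omega)\,\omega_3\big)\dx r\dx\omega\le\mu^{\rm w}(\{1\le|x|\le1+t\})\,. $$
Letting $t\to0$ and enlarging $V$ gives $c_*\int_{\Sph}(1-v\omega_3)\dx\omega\le\mu^{\rm w}(\Sph)$. Adding \eqref{eq:BV} and using \eqref{eq:mass} proves the claim.
\end{proof}

\section{Upper bound}

A single horizontal wall would have to end on a disclination. We avoid this by taking two monolayers, one above the other, with the director reversed between them. For $\lambda>1$ close to $1$ and $k\ge1$, let
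$$ \Lambda_k=\{\lambda(ia_1+ja_2):1\le i,j\le k\}\,,\qquad D=\{\lambda(sa_1+ta_2):0<s,t<k+1\}\,, $$
regarded as subsets of $\RR^2$.

\begin{lemma}\label{lem:upper}
Let $X$ be any subset of $\Lambda_k\times\{-2,2\}$. There are $\N$-valued maps $Q_\eta\in\A(X)$, equal to $Q_\infty$ at distance larger than $2$ from $D\times[-3,3]$, such that
$$ \limsup_{\eta\to0}\eta\,\Eex(Q_\eta)\le c_*\big(8\sqrt3\,\lambda^2(k+1)^2+64\lambda(k+1)\big)\,. $$
\end{lemma}

\begin{proof}
\textit{Step 1 (A reference map).} Write $x=(w,x_3)\in\mathbb C\times\RR$. The closed unit discs around the points $w_i\in\Lambda_k$ are disjoint. Multiplying $\prod_i(w-w_i)$ by the exponential of a suitable smooth function, we obtain $F:\mathbb C\to\mathbb C$ which equals $w-w_i$ on the $i$-th disc and has no zeros outside the discs. Let $\chi_0$ be smooth and real valued, equal to $0$ on $[1,\infty)$ and to $\pi$ on $(-\infty,-1]$. Define
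$$ \mm_0(x)=\frac{\big(e^{i\chi_0(x_3)}F(w),\ |x_3|-2\big)}{\big|\big(F(w),\ |x_3|-2\big)\big|}\,. $$
This map equals $\nu$ on the upper spheres and $-\nu$ on the lower ones. It is locally Lipschitz in $\overline{\Omega_X}$, except for a hedgehog singularity at each unoccupied site, so it belongs to $H^1_{\rm loc}$. Let $\psi_0$ be the angle between $\mm_0$ and $\ee_3$, and let $W=D\times(-2,2)$. Then $\psi_0\ge\pi/2$ in $W$, while $\psi_0$ stays away from $\pi$ on bounded subsets of the complement of $W$.

\textit{Step 2 (Transition layers).} We insert the one dimensional optimal profile of \cite{ABL2}. Put $\ell=\sqrt[4]{2/3}\,s_*\eta$. Let $b(x)$ be the distance from $x$ to $\partial W\cup\partial\Omega_X$, with a minus sign in $W$. Let $\chi$ be a cutoff which equals $1$ within distance $1$ of $D\times[-3,3]$ and $0$ beyond distance $2$. Define $\mm$ to have the same azimuth as $\mm_0$ and the polar angle $\psi$ given by
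$$ \tan(\psi/2)=\chi\,e^{-b/\ell}\tan(\psi_0/2)\,. $$
Then $Q_\eta=s_*(\mm\otimes\mm-\frac13\id)$ satisfies the boundary condition, and
$$ \eta\,\Eex(Q_\eta)=\frac{c_*}2\int_{\Omega_X}\ell|\nabla\mm|^2+\frac{\sin^2\psi}\ell\dx x\,. $$
The region where $\chi<1$ contributes an exponentially small amount. Where $\chi=1$, the bounds on $\psi_0$ give $\sin\psi\le Ce^{-|b|/\ell}\sin\psi_0$, and hence
$$ |\nabla\mm|\le\frac{\sin\psi}\ell+C|\nabla\mm_0|\,. $$
Consequently $\eta\,\Eex(Q_\eta)\le(1+\sqrt\ell)\,c_*\int\ell^{-1}\sin^2\psi\dx x+O(\sqrt\ell)$.

\textit{Step 3 (The limit).} We evaluate the last integral in normal coordinates along the smooth pieces of $\partial W\cup\partial\Omega_X$. By the exponential decay of $\sin\psi$, small neighbourhoods of the edges and of the singular points contribute arbitrarily little. In the limit, a side on which $b>0$ contributes $1-\cos\psi_0$ per unit area, and a side on which $b<0$ contributes $1+\cos\psi_0$. Thus each sphere contributes $\int_{\Sph}(1-|\omega_3|)\dx\omega=2\pi$, and $\partial W\cap\Omega_X$ contributes twice its area. Each sphere removes the area $\pi$ from $\partial W$, so the total is
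$$ 2\Hd^2(\partial W)=4|D|+8\Hd^1(\partial D)=8\sqrt3\,\lambda^2(k+1)^2+64\lambda(k+1)\,.\qedhere $$
\end{proof}

\begin{proof}[Proof of the upper bound in \eqref{eq:energy}]
Given $n$, we apply Lemma \ref{lem:upper} with $k=\lceil\sqrt{n/2}\,\rceil$ and $\lambda$ close to $1$. For small $\eta$ this yields a cluster of $n$ particles with rescaled energy at most $4\sqrt3\,c_*n+C\sqrt n$, whose field equals $Q_\infty$ outside a bounded set. Choose integers $N_0(\eta)\to\infty$ so slowly that this holds for all $n\le N_0(\eta)$. If $N>N_0$, we place at most $2N/N_0$ such clusters far apart. Their energies add, and we obtain the claim with $\epsilon(\eta)=2C/\sqrt{N_0(\eta)}$.
\end{proof}

\section{Limit problem and crystallization}

\subsection{The optimal cell}

\begin{theorem}\label{thm:cell}
Let $K$ be the cell of the point $0$ in any packing. Then
$$ J_K(v)\ge4\sqrt3\qquad\text{for all }v\in BV(K,[-1,1])\,. $$
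If equality holds, then six of the neighbours form a regular hexagon of radius $2$ in the plane $\{x_3=0\}$, and $v=\sgn\,x_3$.
\end{theorem}

We introduce the notation
$$ \tau=\frac{\sqrt3}\pi-\frac12\approx0.0513\,,\qquad A(\omega)=\frac{\rho(\omega)^2-1}2\le\frac16\,. $$
The function $A$ is the area of a radial wall in $K$ per unit length of its trace on $\Sph$. The number $2\pi\tau=2\sqrt3-\pi$ is the area of the gaps around one disc of the hexagonal packing.

A wall is cheap where it passes close to a neighbour. We compensate for this with a map $P$ which contracts each cap towards its centre. A wall gains the full benefit of a cap only by crossing it diametrically, so $P$ will leave some room in the azimuthal direction. This room pays for neighbours which are not at the height of the equator.

\begin{lemma}\label{lem:P}
Define $P:\Sph\to\Sph$ as the identity outside the caps. On $C_j$, with $\alpha=\alpha_j$, let
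$$ P(\vartheta,\phi)=(\Theta(\vartheta),\phi)\,,\qquad \Theta(\vartheta)=\alpha\,\frac{\tan\vartheta-\vartheta}{\tan\alpha-\alpha}\,. $$
Then $P$ is Lipschitz, and on $C_j$ its stretching factors $p=\Theta'$ and $q=\sin\Theta/\sin\vartheta$ satisfy
$$ \tau p\le k_jA\,,\qquad q\le\frac\pi9\,p\,,\qquad 0\le\vartheta-\Theta\le0.214\,. $$
Here $k_j\le1$ is a constant, and $k_j=1$ only if $d_j=1$.
\end{lemma}

\begin{proof}
The map is well defined by Lemma \ref{lem:caps}, and it is continuous because $\Theta(\alpha)=\alpha$. On the cap, $A$ is an affine function of $\tan^2\vartheta$ which is nonnegative at $\vartheta=0$ and equals $\frac16$ at $\vartheta=\alpha$. Therefore
$$ A\ge\frac{\tan^2\vartheta}{6\tan^2\alpha}=\tau(\alpha)\,p\,,\qquad\text{where}\quad \tau(\alpha)=\frac{\tan\alpha-\alpha}{6\alpha\tan^2\alpha}=\frac16\int_0^1\frac{\tan^2(t\alpha)}{\tan^2\alpha}\dx t\,. $$
The integrand is strictly decreasing in $\alpha$, since $x/\sin2x$ is increasing. Moreover $\tau(\pi/6)=\tau$. This proves the first inequality with $k_j=\tau/\tau(\alpha)$.

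Since $\tan\vartheta/\vartheta$ is increasing, $\Theta=\int_0^\vartheta p\le\vartheta p/3$. Together with $\vartheta/\sin\vartheta\le\pi/3$ this gives the second inequality.

Finally, $\Theta\le\vartheta$ by convexity. From $\tan\vartheta-\vartheta\ge\vartheta^3/3$ and $\tan\alpha-\alpha\le3\alpha^3/8$, valid for $\alpha\le\pi/6$, we get
$$ \vartheta-\Theta\le\alpha\max_{0\le t\le1}\big(t-\tfrac89t^3\big)=\frac\alpha{\sqrt6}\le0.214\,.\qedhere $$
\end{proof}

Let $\Phi$ be the longitude about $\ee_3$ and put $\Xi=\Phi\circ P$. We use it only on the band $\{\omega_3^2\le\frac12\}$, whose image under $P$ avoids the poles. There $\mathrm d\Xi$ is a bounded closed form, and its integral over the equator is $2\pi$. Writing $x=r\omega$, we regard functions of $\omega$ as functions of $x$ and set
$$ s=\frac{r^2-1}{2A(\omega)}\in(0,1)\,,\qquad \psi=(1-2\omega_3^2)_+\,,\qquad \Psi=(1-s)\,\psi\,. $$
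The calibration is the vector field
\begin{equation}\label{eq:Z}
Z=\tau\,\nabla\Xi\times\nabla\Psi\,.
\end{equation}
Call a cap \emph{tight} if $d_j=1$ and $\omega_j$ lies on the equator. Let $\Pi$ be the set of points of $K\cap\{x_3=0\}$ whose direction lies in the closure of a tight cap.

\begin{lemma}\label{lem:Z}
One has $|Z|\le1$ in $K$, and the essential supremum of $|Z|$ is less than $1$ on every compact subset of $K\setminus\Pi$. On $\Sph$,
\begin{equation}\label{eq:Zbdry}
|Z\cdot\ee_r|\le\frac{2\sqrt2}3\,|\omega_3|\,,\qquad \int_{\Sph}\sgn(\omega_3)\,Z\cdot\ee_r\dx\omega=-4\pi\tau\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $z=\omega_3$. Since $Z$ vanishes for $z^2>\frac12$, we assume $z^2\le\frac12$. Denote the gradient on the unit sphere by $\nabla_\omega$, and let $Y=\tau\nabla_\omega\Xi/A$. We first work over a cap $C_j$, with the orthonormal frame $\ee_r,\ee_\vartheta,\ee_\phi$.

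\textit{Step 1 (Reduction to the sphere).} From $\mathrm dA/\mathrm d\vartheta=\rho^2\tan\vartheta$ we find
$$ \nabla s=\frac rA(\ee_r-\sigma\ee_\vartheta)\,,\qquad \sigma=\frac{s\rho^2}{r^2}\tan\vartheta\,. $$
Because $r^2=1-s+s\rho^2$, we have $0\le\sigma\le\tan\vartheta\le1/\sqrt3$. Substituting into \eqref{eq:Z},
\begin{equation}\label{eq:Zexp}
Z=-\psi\,Y\times\ee_r+\psi\sigma\,Y\times\ee_\vartheta+(1-s)\frac A{r^2}\,Y\times\nabla_\omega\psi\,.
\end{equation}
The first term is tangential and the other two are radial. Hence
$$ |Z|^2\le\psi^2|Y|^2+\frac23\psi^2Y_\phi^2+\frac1{18}|\nabla_\omega\psi|^2|Y|^2\le\Big(\psi^2+\frac{|\nabla_\omega\psi|^2}{18}\Big)\Big(Y_\vartheta^2+\frac53Y_\phi^2\Big)\,. $$
As $|\nabla_\omega\psi|^2=16z^2(1-z^2)$, the first factor equals $1-\frac{28}9z^2(1-z^2)$, which is at most $1-\frac{14}9z^2$.

\textit{Step 2 (The second factor).} Let $z'$ be the third coordinate of $P\omega$. Let $\chi$ be the angle at $P\omega$ between $\ee_\vartheta$ and the eastward direction, and put $y=|\sin\chi|$. The chain rule gives
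$$ |\nabla_\omega\Xi\cdot\ee_\vartheta|=\frac{p\,|\cos\chi|}{\sqrt{1-z'^2}}\,,\qquad |\nabla_\omega\Xi\cdot\ee_\phi|=\frac{q\,y}{\sqrt{1-z'^2}}\,. $$
By Lemma \ref{lem:P} and $\frac53(\pi/9)^2<\frac14$,
\begin{equation}\label{eq:Y1}
Y_\vartheta^2+\frac53Y_\phi^2\le k_j^2\,\frac{1-\frac34y^2}{1-z'^2}\,.
\end{equation}
With $\Delta=\vartheta-\Theta$ we have $\omega=\cos\Delta\,P\omega+\sin\Delta\,\ee_\vartheta(P\omega)$. The third component of $\ee_\vartheta(P\omega)$ has modulus at most $y$. Therefore
$$ |z'|\le\frac{|z|}{\cos\Delta}+y\tan\Delta\le1.025\,|z|+0.22\,y\,. $$
Since $\frac23(1.025)^2+\frac{16}3(0.22)^2<0.96$, the Cauchy-Schwarz inequality yields
$$ z'^2\le0.96\Big(\frac32z^2+\frac3{16}y^2\Big)\,. $$
On the other hand, $z^2\le\frac12$ implies
$$ \Big(1-\frac34y^2\Big)\Big(1-\frac32z^2\Big)\le1-\frac32z^2-\frac3{16}y^2\,. $$
Combining the last two inequalities, we obtain
\begin{equation}\label{eq:Y2}
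\frac{1-\frac34y^2}{1-z'^2}\le\frac1{1-\frac32z^2}\,,
\end{equation}
with strict inequality unless $z=y=0$.

\textit{Step 3 (The bound in $K$).} Over $C_j$ we have shown that
$$ |Z|^2\le k_j^2\Big(1-\frac{14}9z^2\Big)\frac{1-\frac34y^2}{1-z'^2}\le1\,. $$
The middle expression is a continuous function of $(\vartheta,\phi)$ on the closed range of these coordinates within the band. It equals $1$ only if $k_j=1$ and $z=y=0$. In that case $z'=0$, and the great circle through $\omega_j$, $P\omega$ and $\omega$ is the equator. So the cap is tight and the point lies in $\Pi$.

Outside the caps, $\sigma=0$ and $|Y|^2=36\tau^2/(1-z^2)\le0.1/(1-\frac32z^2)$. Step 1 then gives $|Z|^2\le0.1$.

\textit{Step 4 (The flux).} On $\Sph$ we have $s=\sigma=0$. By \eqref{eq:Zexp}--\eqref{eq:Y2} and the bound on $Y$ outside the caps,
$$ |Z\cdot\ee_r|\le\frac16|Y||\nabla_\omega\psi|\le\frac23|z|\sqrt{\frac{1-z^2}{1-\frac32z^2}}\le\frac{2\sqrt2}3|z|\,. $$
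Moreover $Z\cdot\ee_r\dx\omega=\tau\,\mathrm d\Xi\wedge\mathrm d\psi$, and $\psi=1$ on the equator. By Stokes' theorem this form has integral $-2\pi\tau$ over the upper hemisphere and $2\pi\tau$ over the lower one.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cell}]
The field $Z$ is bounded and divergence free. Its normal component vanishes on the outer boundary of $K$, because $\Psi=0$ there. Take smooth functions $v_n$ with $|v_n|\le1$ which converge strictly to $v$ in $BV(K)$ and have the same trace on $\Sph$. Then
\begin{equation}\label{eq:green}
\int_KZ\cdot\nabla v_n\dx x=-\int_{\Sph}v\,Z\cdot\ee_r\dx\omega\,.
\end{equation}
To justify this at a contact point, cut off in a ball of radius $t$ around it; the error tends to zero with $t$ because $Z$ and $v_n$ are bounded.

Put $I=\int_{\Sph}|\omega_3|\,(1-v\,\sgn\,\omega_3)\dx\omega\ge0$. From \eqref{eq:green} and Lemma \ref{lem:Z},
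$$ |Dv|(K)\ge4\pi\tau-\frac{2\sqrt2}3\,I\,. $$
The boundary term in \eqref{eq:J} equals $2\pi+I$, and $2\pi+4\pi\tau=4\sqrt3$. Thus
$$ J_K(v)\ge4\sqrt3+\Big(1-\frac{2\sqrt2}3\Big)I\ge4\sqrt3\,. $$

Suppose that $J_K(v)=4\sqrt3$. Then $I=0$, so that $v=\sgn\,\omega_3$ on $\Sph$, and $|Dv|(K)=4\pi\tau$. For $0\le\zeta\in C_c(K\setminus\Pi)$ and small $t>0$ we have $|Z|\le1-t\zeta$. Then \eqref{eq:green} gives $4\pi\tau\le|Dv|(K)-t\int\zeta\dx|Dv|$. Hence $Dv$ is concentrated on $\Pi$. It follows that $v$ is constant on each of the connected sets $K\cap\{\pm x_3>0\}$, and the trace shows that $v=\sgn\,x_3$.

Each tight cap contributes to $\Pi$ the area
$$ \int_{-\pi/6}^{\pi/6}\frac{\tan^2\vartheta}2\dx\vartheta=\frac1{\sqrt3}-\frac\pi6=\frac{\pi\tau}3\,. $$
Since $4\pi\tau=|Dv|(K)\le2\Hd^2(\Pi)$, there are at least six tight caps. Six disjoint arcs of length $\pi/3$ fill the equator, so the corresponding neighbours form a regular hexagon.
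\end{proof}

\subsection{Ground states}

\begin{proof}[Proof of the lower bound in \eqref{eq:energy} and of Theorem \ref{thm:main}, part 2]
Let $m(\eta)$ be the infimum of $\eta\,\Eex(Q,K(X,x))$ over all configurations $X$, all $x\in X$ and all $Q\in\A(X)$. Let $m_\delta(\eta)$ be the same infimum restricted to particles $x$ which are not $\delta$-regular. Along any sequence we can translate $x$ to the origin and extract a subsequence for which the neighbours converge. Proposition \ref{prop:lower} and Theorem \ref{thm:cell} therefore give
$$ \liminf_{\eta\to0}m(\eta)\ge4\sqrt3\,c_*\,,\qquad \liminf_{\eta\to0}m_\delta(\eta)>4\sqrt3\,c_*\,. $$
Indeed, equality in the second relation would produce a limit cell with a horizontal hexagon of neighbours, and the particles in the sequence would eventually be $\delta$-regular. We enlarge $\epsilon(\eta)$ so that $m(\eta)\ge4\sqrt3\,c_*-\epsilon(\eta)$. Summing over the disjoint cells proves the lower bound in \eqref{eq:energy}, and also \eqref{eq:coercive} for $R=2$.

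For general $R$, we claim that there is $\delta'>0$ with the following property: if all particles in $B_{R+4}(x)$ are $\delta'$-regular, then $x$ is $(R,\delta)$-crystalline. By compactness it suffices to consider a packing in which every point of $B_{R+3}(x)$ has an exact horizontal hexagon of neighbours. If $y'$ belongs to the hexagon of $y$, then $y$ belongs to the hexagon of $y'$, since otherwise it would be at distance less than $2$ from one of its vertices. The two hexagons thus lie in the same lattice. Every nonzero point of $\Lambda$ has a nearest neighbour closer to the origin, so the claim follows by induction on the distance from $x$.

A ball of radius $R+4$ contains at most $(R+5)^3$ centres. Hence $N_{R,\delta}\le(R+5)^3N_{2,\delta'}$, which proves \eqref{eq:coercive}. The bound for almost ground states follows by comparison with \eqref{eq:energy}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}, part 3]
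Choose $\delta_0$ small. For $\delta\le\delta_0$, the particles adjacent to a $\delta$-regular particle are exactly the six of its hexagon, and two of these six are adjacent if and only if they are consecutive.

Fix a raft $\mathcal R$ and let $n(\mathcal R)$ be the number of irregular particles adjacent to it. Consider all triangles of mutually adjacent particles with at least one vertex in $\mathcal R$. Let $\theta:\RR^2\to\mathbb N$ be the sum of the indicator functions of their horizontal projections. An edge with an endpoint in $\mathcal R$ belongs to exactly two of these triangles, whose projections lie on opposite sides of it. It does not contribute to $D\theta$. Every other edge joins two irregular particles adjacent to $\mathcal R$. Since each particle is adjacent to a bounded number of others, $|D\theta|(\RR^2)\le Cn(\mathcal R)$. Each point of $\mathcal R$ is a vertex of six triangles of projected area at least $1$. The Sobolev inequality in $BV(\RR^2)$ gives
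$$ \#\mathcal R\le\int\theta\le\int\theta^2\le\frac{|D\theta|(\RR^2)^2}{4\pi}\le Cn(\mathcal R)^2\,. $$
Summing over the rafts, we find $\sum_{\mathcal R}\sqrt{\#\mathcal R}\le CN_{2,\delta}$. The rafts with at most $M$ particles thus contain at most $C\sqrt M\,N_{2,\delta}$ particles in total. We add the $N_{2,\delta}$ irregular particles and apply part 2.
\end{proof}

\subsection{Positive temperature}

\begin{proof}[Proof of Theorem \ref{thm:gibbs}]
Let $\gamma$ be the constant in \eqref{eq:coercive}. The field constructed in Lemma \ref{lem:upper} equals $Q_\infty$ outside a box with sides $3\lambda(k+1)+4$, $\sqrt3\lambda(k+1)+4$ and $10$. As $k\to\infty$ and $\lambda\to1$, the volume of this box per site tends to $15\sqrt3<30$, and the energy bound per site tends to $4\sqrt3\,c_*$. We fix $k$ large and $\lambda$ close to $1$. For large $N$ the cube then contains $\lceil N/(2k^2)\rceil$ disjoint translates of the box. For small $\eta$ we obtain a configuration $X^0$ in the cube with
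$$ \eta\,\Eex(X^0)\le\big(4\sqrt3\,c_*+\gamma t/4\big)N\,. $$

Now move each centre by at most $h$. This can be realized by a diffeomorphism which is a translation on each particle, equals the identity outside the disjoint balls of radius $\lambda$ around the original centres, and has a differential within $Ch/(\lambda-1)$ of the identity. Composition with it preserves the boundary condition and changes the energy by a factor of at most $1+Ch/(\lambda-1)$. The same argument shows that $\Eex(X)$ is continuous in $X$, so that $\mathbb P$ is well defined.

For a small $h$ independent of $N$ and $\eta$, all these configurations satisfy $\eta\,\Eex(X)\le(4\sqrt3\,c_*+\gamma t/2)N$. Counting permutations, they fill a set of measure $N!\,|B_h|^N$ in $\RR^{3N}$. We use this set to bound the partition function from below, and \eqref{eq:coercive} on the event $N_{R,\delta}\ge tN$. This gives
$$ \mathbb P\big(N_{R,\delta}\ge tN\big)\le\frac{(N/\varrho)^N}{N!\,|B_h|^N}\exp\Big(-\frac{(\gamma t/2-\epsilon(\eta))N}{\eta T}\Big)\,. $$
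The prefactor is at most $(e/(\varrho|B_h|))^N$, and it is absorbed by the exponential when $\eta$ is small.
\end{proof}

\end{document}
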